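\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\MM{{\mathcal M}} \def\PP{{\mathcal P}} \def\TT{{\mathcal T}}
\def\FF{{\mathcal F}} \def\XX{{\mathcal X}} \def\OO{{\mathcal O}}
\def\HH{{\mathcal H}} \def\KK{{\mathcal K}}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}}
\def\C{{\mathbb C}} \def\D{{\mathbb D}} \def\Ci{{\mathbb S}^1}
\def\Homeo{{\rm Homeo}} \def\PSL{{\rm PSL}_2(\R)}
\def\oM{\overline M} \def\oT{\overline\TT} \def\db{\bar\partial}

\begin{document}

\title{\bf Finite index subgroups of the mapping class groups acting on the line and on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\Sigma$ be a closed oriented surface of genus $\rho$, and let $\Gamma$ be an arbitrary finite index subgroup of its mapping class group. We prove that, if $\rho\ge5$, then every action of $\Gamma$ on the line by orientation preserving homeomorphisms is trivial. In particular, the mapping class group is not virtually left-orderable. The same holds with one puncture. We prove that, if $\rho\ge15$, then every action of $\Gamma$ on the circle by homeomorphisms has finite image. For this we show that, if $\rho\ge15$, then $H^2(\Gamma;\Q)\simeq\Q$.
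\end{abstract}

\noindent
{\bf AMS Subject Classification:} Primary 57K20. Secondary 20F60, 37E10, 14H10.

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface of genus $\rho$, let $\PP$ be a finite set of punctures in its interior, and let $\MM(\Sigma,\PP)$ be the mapping class group. A group is {\it left-orderable} if it has a total order invariant under left multiplication, and {\it biorderable} if it has one invariant on both sides. By an {\it action on the line} we mean a homomorphism to $\Homeo_+(\R)$. A countable group is left-orderable if and only if it has a faithful action on the line.

Bonatti and Paris \cite{BP} proved that roots are unique in the pure subgroups of $\MM(\Sigma,\PP)$. Among these are the kernels $\Gamma(k)$, $k\ge3$, of the actions on $H_1(\Sigma\setminus\PP;\Z/k\Z)$. As unique roots are a feature of the biorderable groups, they recall the question whether $\Gamma(k)$ is biorderable. Behind it lies a more basic problem: is torsion the only obstruction to ordering a mapping class group? If $\partial\Sigma\ne\emptyset$, then $\MM(\Sigma,\PP)$ is left-orderable \cite{RW}. For $\Sigma$ closed, Paris \cite{Paris} asked whether torsion free subgroups such as $\Gamma(k)$ are orderable, and Farb \cite[Section 6]{Farb} asked whether some finite index subgroup acts faithfully on the line or on the circle. Our two main results are the following.

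\bigskip\noindent
{\bf Theorem \ref{line}.} {\it Let $\Sigma$ be closed of genus $\rho\ge5$, let $|\PP|\le1$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma,\PP)$. Then every action of $\Gamma$ on the line is trivial. In particular, $\Gamma$ is not left-orderable.}

\bigskip\noindent
{\bf Theorem \ref{circle}.} {\it Let $\Sigma$ be closed of genus $\rho\ge15$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma)$. Then every homomorphism $\Gamma\to\Homeo(\Ci)$ has finite image.}

\bigskip
Some bound on the genus is needed, since $\MM(\Sigma)$ is virtually biorderable for $\rho\le2$. Moreover, Theorem \ref{circle} fails with one puncture, because of Nielsen's action on the circle at infinity.

The earlier results that we know use either torsion or regularity. Mann and Wolff \cite{MW} used torsion to classify the circle actions of the whole group $\MM(\Sigma,\PP)$ for $|\PP|=1$, and Parwani \cite{Par} ruled out non-trivial $C^1$ actions of the whole group in genus $\ge6$. For finite index subgroups, faithful $C^2$ actions were ruled out by Baik, Kim and Koberda \cite{BKK}, and faithful piecewise linear ones by Dinamarca, Escayola, Kim and Koberda \cite{DEKK}, who note that even the $C^1$ case appears to be open. Our theorems are the analogues of those of Ghys \cite{Gh1} and of Deroin and Hurtado \cite{DH} for the higher rank lattices.

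The passage from the line to the circle rests on the following result. It was proved by Harer \cite{Ha1} for $\MM(\Sigma)$ itself and by Putman \cite{Pu2} for the groups $\Gamma(k)$.

\bigskip\noindent
{\bf Theorem \ref{H2}.} {\it Let $\Sigma$ be closed of genus $\rho\ge15$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma)$. Then $H^2(\Gamma;\Q)$ is one-dimensional, spanned by the Hodge class $\lambda$.}

\bigskip
Theorem \ref{line} has two ingredients, and both are proved here in full. The first one (Proposition \ref{kahler}) turns a non-trivial action of a quasi-projective group on the line into a virtual homomorphism onto $\Z$, provided the loops at infinity have bounded orbits. The second one (Proposition \ref{b1}) is the vanishing of the virtual first Betti number in genus $\ge5$, which was asked for by Ivanov \cite{Iv2}. It also rules out biorderable finite index subgroups for surfaces of genus $\ge5$ with any boundary and punctures, since a non-trivial finitely generated biorderable group maps onto $\Z$. For congruence subgroups this vanishing is due to Hain \cite{Hain}.

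Several ideas come from elsewhere. The harmonic foliations of Section 6 are a continuous version of the harmonic actions of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, as used in \cite{DH}, and Lemma \ref{action} is a variant of Deroin's almost periodic actions \cite{De}. The scheme which goes from harmonic to pluriharmonic, and then to a map to a curve, is that of Siu \cite{Siu}, Sampson \cite{Sa}, and Gromov and Schoen \cite{GS}. The cohomological results come from the fact that the first infinitesimal neighborhood of a boundary stratum of the moduli space does not split. Keel \cite{Keel} used an obstruction of this kind, on the square of a curve, to show that the $\psi$-classes are not semiample in characteristic $0$ (see also \cite{Choi}). Lemma \ref{detect} is the induction of Arbarello and Cornalba \cite{AC}, which was applied to finite covers by Boggi (see \cite{Pu3}).

We do not claim that our bounds on the genus are optimal, and we leave the following open.

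\bigskip\noindent
{\bf Question 1.} Is $\MM(\Sigma)$ virtually left-orderable for $\Sigma$ closed of genus $3$ or $4$? Does Theorem \ref{circle} hold for $5\le\rho\le14$?

\bigskip\noindent
{\bf Question 2} (after \cite{MW}){\bf .} For $|\PP|=1$ and $\rho$ large, does every circle action with infinite image of a finite index subgroup come from Nielsen's action, up to semi-conjugacy and finite covers?

\section{Preliminaries}

Unless otherwise stated, $\Sigma$ is closed of genus $\rho\ge5$, $n=|\PP|$, and $\MM$ is the subgroup of $\MM(\Sigma,\PP)$ which fixes each puncture. For a subsurface $S$, the group $\MM(S)$ fixes $\partial S$ and each puncture of $S$. For $\Gamma\subset\MM$ we denote by $\Gamma_S$ the preimage of $\Gamma$ in $\MM(S)$. The Dehn twist along $d$ is $\tau_d$. We call $\Gamma$ {\it good} if it is normal of finite index in $\MM$ and contained in $\Gamma(3)$. Every finite index subgroup contains a good one. Cohomology has coefficients in $\Q$ or $\C$. Standard facts on the mapping class groups can be found in \cite{FM}.

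\subsection{Dehn twists and translation numbers}

The first lemma is a form of a result of Bridson \cite{Br} and Putman \cite{Pu1}. The second one is well known.

\begin{lemma}\label{transfer}
Let $d$ be a boundary component of a connected surface $S$, let $G$ be a finite index subgroup of $\MM(S)$, and let $\chi:G\to\R$ be a homomorphism which is non-zero on a power of $\tau_d$. Then $S$ has genus $\le1$. If the genus is $1$ and $\partial S=d$, then $\chi$ is non-zero on a power of a non-separating twist.
\end{lemma}

\begin{proof}
The transfer of $\chi$ is a homomorphism $\MM(S)\to\R$ whose value on $f$ is a sum of values of $\chi$ on powers of conjugates of $f$. It is non-zero on $\tau_d$, because $\tau_d$ is central. Now, $\MM(S)$ has finite abelianization in genus $\ge2$, and in the second case it is generated by non-separating twists.
\end{proof}

\begin{lemma}\label{commute}
Let $G_1,G_2$ be commuting subgroups of $\Homeo_+(\Ci)$. For some $i$, the translation number is a homomorphism on the group of all lifts to $\R$ of the elements of $G_i$.
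\end{lemma}

\begin{proof}
The conclusion holds for a group which preserves a probability measure, and it is invariant under semi-conjugacy. So, assume that $G_2$ has no finite orbit. Then it has a unique minimal set \cite[Proposition 5.6]{Gh2}, which $G_1$ preserves. After collapsing the gaps, $G_2$ is minimal, thus an element of $G_1$ fixes either no point or all points. By H\"older's theorem, $G_1$ acts through an abelian group, hence it preserves a measure.
\end{proof}

\subsection{Moduli spaces}

Let $\Gamma$ be of finite index in $\MM$, and let $S$ be a connected essential subsurface. Let $\TT(S)$ be its Teichm\"uller space, the boundary components being viewed as punctures, and let $\oT(S)$ be the space of marked stable curves. Set $M_S=\TT(S)/\Gamma_S$ and $\oM_S=\oT(S)/\Gamma_S$. We omit $S$ when $S=\Sigma$, and we write $\oM_{g,m}$ for the Deligne--Mumford spaces. Attaching a fixed curve in place of $\Sigma\setminus S$ gives a map $\oM_S\to\oM$, well defined up to homotopy. We use the following facts (see \cite{ACG}, \cite{Iv1}, \cite{Pu3}).

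\begin{itemize}
\item[(a)] $\oM_S$ is a projective variety with quotient singularities, finite over a Deligne--Mumford space. So, Poincar\'e duality, the Hodge decomposition and the Lefschetz $(1,1)$-theorem hold for it.
\item[(b)] If $\Gamma$ is good, then the stabilizer in $\Gamma$ of a point of $\oT$ consists of products of twists along the pinched curves.
\item[(c)] The natural map $H^k(\oM_S)\to H^k(\Gamma_S)$ is injective for $k=1$, and its image consists of the classes which vanish on all powers of twists. For $k=2$, its kernel is spanned by the boundary divisors and the $\psi$-classes of the components of $\partial S$.
\item[(d)] \cite{AC} We have $H^1(\oM_{g,m})=0$. For $g\ge3$, a basis of $H^2(\oM_{g,m})$ is formed by $\lambda$, the $\psi_i$'s, the class $\delta_{\rm irr}$, and the classes of the divisors of curves with a separating node. For $g=2$ one omits $\lambda$, which equals $\frac1{10}\delta_{\rm irr}$ plus separating classes.
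\end{itemize}

\subsection{Four subsurfaces}

Cut $\Sigma$ into three pieces: a surface $Y_0$ of genus $\rho-3$ with one boundary component $d$, which contains $\PP$; a pair of pants with boundary $d\cup c\cup c'$; and a surface $Z$ of genus $2$ with boundary $c\cup c'$. Let $Y$ be the union of $Y_0$ and the pants, and let $W$ be the union of the pants and $Z$. So, $W$ has genus $3$ and boundary $d$.

The groups $\MM(Y)$ and $\MM(W)$ generate $\MM$. For $n=0$, this is because the Humphries generators can be placed so that each lies in one of them. The general case follows from the Birman exact sequence, since the loops in $Y$ and their images under $\MM(W)$ generate the fundamental group.

Let $Y^-$ be $Y$ with a disk glued along $c$, and let $q:\MM(Y)\to\MM(Y^-)$ be the induced map. Its restriction to $\MM(Y_0)$ is an isomorphism. We call a class of $H^k(\Gamma)$ {\it reduced} if its restriction to $\Gamma_Y$ is pulled back from $q(\Gamma_Y)$.

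\begin{lemma}\label{formal}
Let $\Gamma$ be good, and let $\HH\subset H^k(\Gamma)$ be an $\MM$-invariant subspace of reduced classes. Let $\theta\in\HH$, and let $\theta^\MM$ be its average under $\MM/\Gamma$. Then $\theta-\theta^\MM$ vanishes on $\Gamma_{f(Y)}$ for all $f\in\MM$.
\end{lemma}

\begin{proof}
Let $\KK\subset\HH$ be the space of classes which vanish on $\Gamma_Y$. It is invariant under $\MM(Y)$. Since $q(\Gamma_{Y_0})$ has finite index in $q(\Gamma_Y)$, it is also the space of classes which vanish on $\Gamma_{Y_0}$, thus it is invariant under $\MM(W)$. So, $\KK$ is $\MM$-invariant. The group $\MM(Z)$ centralizes $\Gamma_Y$, thus it acts trivially on $\HH/\KK$. It normally generates $\MM$, therefore $\MM$ acts trivially on $\HH/\KK$. Hence $\theta-\theta^\MM$ and all its translates lie in $\KK$.
\end{proof}

\begin{lemma}\label{detect}
Let $n=0$, $\rho\ge15$, and let $\Gamma$ be good. A class of $H^2(\oM)$ which vanishes on $\oM_{f(Y_0)}$ for all $f\in\MM$ is zero.
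\end{lemma}

\begin{proof}
Let $S$ have genus $g$ and $m$ boundary components. The virtual cohomological dimension of the corresponding punctured mapping class group is $m-3$ if $g=0$, $4g-5$ if $m=0$, and $4g-4+m$ otherwise \cite{Ha2}. By duality, $H^k_c(M_S)=0$ for $k<m-3$ if $g=0$, and for $k<2g-2+m$ if $g\ge1$. In this range $H^k(\oM_S)$ injects into the cohomology of the boundary. As it is pure of weight $k$, it also injects into the cohomology of the disjoint union of the products which cover the boundary components \cite[8.2.5]{Del}.

Apply this repeatedly, together with the K\"unneth formula, to a non-zero class of $H^2(\oM)$. We find that the class is non-zero either on some $\oM_R$, with $R$ of type $(g,m)=(0,4)$, $(0,5)$, $(1,1)$ or $(1,2)$, or on some $\oM_{R_1}\times\oM_{R_2}$, where $R=R_1\sqcup R_2$ and each $R_i$ is of type $(0,4)$ or $(1,1)$. In all cases $\chi(R)\ge-4$, $R$ has at most $8$ boundary components, and $\Sigma\setminus R$ has at most $7$ components. If all of these had genus $\le2$, we would get $2\rho-2\le4+2\cdot7+8$, that is, $\rho\le14$. So, one of them contains some $f(W)$, and $R\subset f(Y_0)$.
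\end{proof}

\subsection{Smoothing a node}\label{node}

Consider a node of a stable curve, with branches $z,w$ and local coordinates $u,v$ centered at them. Let $e(u,v)$ be the first order deformation given by $uv=\varepsilon$ near the node, glued by means of $u$ and $v$ to the trivial deformation of the rest of the curve. Let $\partial_u$ and $\partial_v$ be the deformations which move $z$ and $w$. The tensor $e(u,v)\,du\,dv$ does not change when $u$ or $v$ is multiplied by a constant. Moreover,
\begin{equation}\label{shift}
e(u,v')=e(u,v)-\beta\,\partial_u\qquad\text{if } v'=v+\beta v^2+\cdots,
\end{equation}
and symmetrically in $u$. Indeed, write $v'=v\,g(v)$ and $U=u\,g(v)$. The equation $uv'=\varepsilon$ becomes $Uv=\varepsilon$. Where $u\ne0$ we have $v=\varepsilon/u$, because $\varepsilon^2=0$, thus $U=u+\beta\varepsilon$.

We use (\ref{shift}) in two cases. In both, $\Gamma$ is good, $\Sigma=S\cup S'$, the curves of $S\cap S'$ are pinched, $z$ lies on the side of $S$, and $C$ is a fixed smooth projective curve with the genus of $S'$.

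\bigskip\noindent
{\bf Case A:} $(S,S')=(Y,Z)$ and the node is $c$. We let the branches $(w,w')$ of $c,c'$ run over $Q=C\times C$. Over the diagonal $\Delta$ they lie on a rational component, attached to $C$ at a node $d'$.

\bigskip\noindent
{\bf Case B:} $n=0$, $(S,S')=(W,Y_0)$ and the node is $d$. We let $w$ run over $Q=C$.

\bigskip
Let $K_w$ be the canonical bundle of $C$, pulled back to $Q$ by $w$. The cotangent line $\psi_w$ at $w$ is $K_w(\Delta)$ in Case A and $K_w$ in Case B. For a line bundle $L$ on $Q$, let $[L]\in H^1(Q,\psi_w)$ be the image of its Atiyah class $(d\log g_{ij})$ under $\Omega^1_Q\to K_w\to\psi_w$. Cover $Q$ by open sets over which there is a coordinate $v_i$ at $w$. The forms $\beta\,dv$ which compare these coordinates, up to scaling, define a class $\kappa\in H^1(Q,\psi_w)$.

\begin{lemma}\label{kappa}
We have $\kappa=\pm\frac12[K_w]\ne0$. In Case A, we have $[K_{w'}]=[\OO(\Delta)]=0$.
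\end{lemma}

\begin{proof}
Take charts $x_i$ on $C$ and $v_i=x_i-x_i(w)$, divided near $\Delta$ by $x_i(w')-x_i(w)$. The cocycle is $\frac12\,d\log(dx_j/dx_i)$, whence the formula. The class $[K_w]$ is non-zero in Case B, since $C$ has genus $\ge2$.

In Case A, the equality $[K_{w'}]=0$ is obvious. The kernel of $H^1(K_w)\to H^1(K_w(\Delta))$ is the image of $H^0(\OO_\Delta)$, and is spanned by the $dw$-component of the Atiyah class of $\OO(\Delta)$. This has a non-zero K\"unneth component in $H^0(K_C)\otimes H^1(\OO_C)$, whereas the class of $K_w$ is a non-zero element of $H^1(K_C)\otimes H^0(\OO_C)$.
\end{proof}

Set $\Gamma'=\Gamma\cdot\MM(S')$ and $\oM'=\oT/\Gamma'$. Averaging a class of $H^k(\oM)$ under $\MM(S')$ does not change its restriction to $\oM_S$, and gives a class on $\oM'$. We view $\oM'$ as an orbifold, namely as the normalization of the Deligne--Mumford stack in the cover defined by $\Gamma'$. As $\Gamma'\supset\MM(S')$, the above curves define an orbifold map $\TT(S)\times Q\to\oM'$. Along its image $\oM'$ is \'etale over the Deligne--Mumford stack, since the twists along all the pinched curves lie in $\Gamma'$. So, the $e(u,v)$'s are tangent vectors to $\oM'$.

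\section{Holomorphic forms}

\begin{lemma}\label{forms}
Let $\Gamma$ be good and $p\in\{1,2\}$. Every holomorphic $p$-form on $\oM$ vanishes on $\oM_{f(Y)}$ for all $f\in\MM$.
\end{lemma}

\begin{proof}
We first show that the class of such a form $\alpha$ is reduced. We take Case A, and we may assume that $\alpha$ is defined on $\oM'$. Fix a point of $\TT(Y)$, a coordinate $u$ at $z$ and, if $p=2$, a tangent vector $\zeta$ to $\TT(Y)$. The function $\alpha(\partial_u,\zeta)$ is holomorphic on $Q$, hence constant. By (\ref{shift}), the cochain $\alpha(e(u,v_i),\zeta)\,dv_i$ has a coboundary which represents $\pm\alpha(\partial_u,\zeta)\,\kappa$. Since $\kappa\ne0$, we get $\alpha(\partial_u,\zeta)=0$. So, the closed form $\alpha|_{\TT(Y)}$ annihilates the tangent lines of the fibers of $\TT(Y)\to\TT(Y^-)$. It is therefore the pull-back of a closed $q(\Gamma_Y)$-invariant form.

The average of $\alpha$ under $\MM$ is zero by (d). By Lemma \ref{formal}, the class of $\alpha$ vanishes on $\Gamma_{f(Y)}$. By (c), the kernel of $H^p(\oM_{f(Y)})\to H^p(\Gamma_{f(Y)})$ contains no non-zero class of type $(p,0)$.
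\end{proof}

\begin{proposition}\label{b1}
Let $\Sigma$ be a surface of genus $\rho\ge5$, possibly with boundary. Then $H^1(\Gamma;\Q)=0$ for every finite index subgroup $\Gamma$ of $\MM(\Sigma,\PP)$.
\end{proposition}

\begin{proof}
Every curve is a boundary component of a subsurface of genus $\ge2$. So, by Lemma \ref{transfer}, the powers of twists vanish in $H_1(\Gamma;\Q)$. We may thus replace the boundary components by punctures and assume that $\Gamma$ is good. By (c), it suffices to show that $\oM$ has no non-zero holomorphic $1$-form.

Let $(\alpha_j)$ be a basis of these forms, orthonormal for an $\MM$-invariant Hermitian product. The form $\sum i\alpha_j\wedge\bar\alpha_j$ is invariant, hence it defines a class $\eta\in H^2(\oM_{\rho,n})$. By Lemma \ref{forms}, $\eta$ lies in the kernel of the restriction to $\oM_{\rho-3,n+2}$, whose two extra points $z,z'$ are the branches of $c,c'$.

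This restriction is injective. Indeed, it preserves $\lambda$ and the $\psi_i$'s, and it sends $\delta_{\rm irr}$ to $\delta_{\rm irr}-\psi_z-\psi_{z'}$ plus separating classes. It sends distinct separating classes to sums of separating classes with no common term. These sums are non-empty, because one side of any separating curve has genus $\ge3$. So, by (d), an element of the kernel has zero coefficients on $\delta_{\rm irr}$ and the $\psi_i$'s, then on $\lambda$, and then on the separating classes.

Hence $\eta=0$. Pairing with a power of an ample class shows that all the $\alpha_j$'s vanish.
\end{proof}

\section{The second cohomology group}

\begin{theorem}\label{H2}
Let $\Sigma$ be closed of genus $\rho\ge15$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma)$. Then $H^2(\Gamma;\Q)$ is one-dimensional, spanned by the Hodge class $\lambda$.
\end{theorem}

In this section $n=0$ and $\rho\ge15$. Restriction to a finite index subgroup is injective in rational cohomology, so we assume that $\Gamma$ is good. By Lemmas \ref{forms} and \ref{detect}, we have $H^{2,0}(\oM)=0$. So, $H^2(\oM)$ and $H^2(\oM')$ are spanned by Chern classes of line bundles.

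\subsection{Line bundles}

We take Case A or Case B. Let $S^-$ be $S$ with a disk glued along the curve of our node, and let $\pi:M_S\to M_{S^-}$ be the map which forgets $z$. Here $M_{S^-}$ is the quotient of $\TT(S^-)$ by the image of $\Gamma_S$. Both spaces are aspherical manifolds, and $\pi$ is a fiber bundle with connected fibers.

There is a smooth complete curve $B\subset M_{S^-}$ such that $\pi_1(B)\to\pi_1(M_{S^-})$ is onto. For a closed surface of genus $\ge3$ this follows from the Lefschetz theorem, because the boundary of the Satake compactification has codimension $\ge2$. With one marked point, take a hyperplane section of the complete surface which lies over such a curve.

Let $\XX\to B$ be obtained from $\pi^{-1}(B)$ by filling in the punctures of the fibers, and let $D$ be the added divisor. In Case B, $D=\emptyset$. In Case A, $\XX$ is a finite cover of the universal curve over $B$, ramified only over the marked section. So, $\XX$ is a smooth projective surface, and $D$ is \'etale over $B$. The vector $\partial_u$ is a local generator of $T_{\XX/B}(-D)$.

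We have an orbifold map $\XX\times Q\to\oM'$. Over a point $x\in D$, one more curve is pinched, of the form $f(d)$ with $f\in\MM(Y)$. There, $\oM'$ is obtained from the Deligne--Mumford stack by extracting a root of the smoothing parameter of that node. The deformations $e(u,v)$ preserve the node, so they are logarithmic vector fields and they lift holomorphically to $\oM'$. The image of $\partial_u$ in $T\oM'$ vanishes along $\{x\}\times Q$. Hence, by (\ref{shift}), a coordinate $u$ gives a homomorphism $e(u,v)\,dv:\psi_w^{-1}\to T\oM'$ over $\{x\}\times Q$. For a line bundle $L$ on $\oM'$, we denote by $[L]_x\in H^1(Q,\psi_w)$ the pull-back of its Atiyah class under this homomorphism.

The pull-back of $L$ to $\XX\times Q$ has the form $L_1\boxtimes L_2$. Indeed, it extends to the product of $\XX$ with the Deligne--Mumford space of $S'$, and the latter has no $H^1$. By (d) and Lemma \ref{kappa}, we have $[L_2]\in\Q\kappa$. Fix a linear form $\varphi$ on $H^1(Q,\psi_w)$ with $\varphi(\kappa)=1$.

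\begin{lemma}\label{connection}
If $[L_2]=0$, then $L_1$ has a holomorphic connection along the fibers of $\XX\to B$, with logarithmic poles along $D$. Its residue at $x\in D$ is a rational multiple of $\varphi([L]_x)$, where $[L]_x$ is computed with the coordinate $u$ on the rational component which is $0$ at $z$, $1$ at the new node, and $\infty$ at the branch of $c'$.
\end{lemma}

\begin{proof}
Let $A$ be the bundle on $\XX$ of pairs formed by a section of $T_{\XX/B}(-D)$ and a first order operator on $L_1$ with that symbol. A connection is a splitting of $A\to T_{\XX/B}(-D)$.

Choose a coordinate $u$ over a small ball $U\subset\XX$. Lift each $e(u,v_i)$ to a section $\hat e_i$ of the pull-back of the Atiyah algebra of $L$. By (\ref{shift}), the differences $\hat e_j\,dv_j-\hat e_i\,dv_i$ define a cocycle on $U\times Q$ with values in $A\boxtimes\psi_w$. Its class lies in $H^0(U,A)\otimes H^1(Q,\psi_w)$ and projects to $\pm\partial_u\otimes\kappa$. Applying $\pm\varphi$, we get a splitting over $U$.

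This splitting does not depend on the lifts, nor on the scaling of $u$. If $u$ is replaced by $u+\beta u^2+\cdots$, then $e(u,v_i)\,dv_i$ changes by $-\beta\,\partial_{v_i}dv_i$, and the class changes by $\pm\beta\,[L_2]=0$. So, the local splittings agree.

At $x\in D$, the fiber of $A$ is canonically $\C\,\partial_u\oplus\C$, and the second component of the class is $\pm[L]_x$. For the coordinate of the statement, $\partial_u$ equals $\pm t\partial_t$ at $x$, where $t$ is the smoothing parameter of the new node. As $t$ is a power of a local equation of $D$, the assertion on the residue follows.
\end{proof}

\begin{lemma}\label{index}
If $L_1$ has such a connection with rational residues, then $c_1(L)|_{M_S}$ is pulled back from $M_{S^-}$.
\end{lemma}

\begin{proof}
The residues are constant on the components $D_j$ of $D$. So, some $L_3=L_1^{\otimes m}(\sum m_jD_j)$, with $m>0$, has a connection along the fibers without poles. This means that $c_1(L_3)\in H^1(\Omega^1_\XX)$ comes from $H^1(\pi^*\Omega^1_B)$. As $B$ is a curve, $c_1(L_3)$ has square zero and is orthogonal to the fiber. By the Hodge index theorem, it is a multiple of the fiber. So, the restriction of $c_1(L)$ to $\pi^{-1}(B)$ is pulled back from $B$.

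In particular, $c_1(L)$ vanishes on the fiber $F$ of $\pi$. By the Leray spectral sequence, the only remaining obstruction lies in $H^1(M_{S^-};H^1(F))$. This group injects into $H^1(B;H^1(F))$, because $\pi_1(B)\to\pi_1(M_{S^-})$ is onto.
\end{proof}

\begin{lemma}\label{reduced}
Every class of $H^2(\oM)$ has a reduced image in $H^2(\Gamma)$.
\end{lemma}

\begin{proof}
Let $\theta\in H^2(\oM;\Q)$. In either case, after averaging and scaling, we have $\theta=c_1(L)$ with $L$ on $\oM'$. The boundary divisor of $\oM_{\rho,0}$ which corresponds to our node restricts on $Q$ to $-\psi_w-\psi_{w'}$ in Case A, and to $-\psi_w$ in Case B. By Lemma \ref{kappa}, we get $[L_2]=0$ by adding to $\theta$ a rational multiple of this divisor and scaling again.

We start with Case B. There are no residues, so Lemmas \ref{connection} and \ref{index} show that every rational class $\theta$ restricts to $m\psi+\pi^*\beta$ on $M_W$, with $m\in\Q$. The class $\beta$ extends to $\oM_{W^-}$, since it is a multiple of $\pi_*((\theta-m\psi)\psi)$. Hence
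\begin{equation}\label{decomp}
\theta|_{\oM_W}=m\psi+\pi^*\beta+\text{a rational combination of boundary divisors}.
\end{equation}
We may take $\beta$ of type $(1,1)$.

Now we take Case A. Boundary divisors vanish in $H^2(\Gamma)$, so, by the same two lemmas, it suffices to prove that $[L]_x\in\Q\kappa$ for all $x\in D$. Translating by an element of $\MM(Y)$, we may assume that the curve pinched at $x$ is $d$.

With the coordinate of Lemma \ref{connection}, the smoothing $uv=\varepsilon$ absorbs the rational component. It puts the branch of $c'$ at $v=0$ and the node $d$ at $v=\varepsilon$. This has the following meaning. Let $\hat C^3$ be the blow-up of $C^3=\{(w,w',y)\}$ along the small diagonal. It parametrizes the stable curves of type $W$ obtained by gluing $w$ to $w'$ and marking $y$. Then $\{x\}\times Q$ is the strict transform of $\{y=w\}$, and $e(u,v)$ is the vector which moves $y$ only. A neighborhood of this strict transform maps to $\oT(W)/\Gamma'_W$, and (\ref{decomp}) descends to that space by averaging.

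We evaluate the terms of (\ref{decomp}). The class $\pi^*\beta$ contributes $0$ to $[L]_x$, because $\pi$ forgets $y$. The only branches of the boundary which meet $\{x\}\times Q$ are those of the nodes $c,c',d'$. On our neighborhood, the branch of $c$ cuts out the strict transform of $\{y=w\}$. The branch of $d'$ cuts out the exceptional divisor, which coincides there with the preimage of $\{w=w'\}$. The line bundle of the branch of $c'$ is the product of the tangent lines at $w$ and $w'$. So, these three bundles, as well as $\psi$, are products of powers of canonical bundles and of diagonals pulled back from $C^3$.

Among the latter, only $K_y$, $\Delta_{yw'}$ and $\Delta_{yw}$ involve $y$. The first two contribute $[K_w]$ and $[\OO(\Delta)]=0$. The third one contributes $-\frac12[K_w]$. Indeed, along the diagonal, the $dy$- and $dw$-components of its Atiyah class are equal by symmetry, and their sum is the class of $K_C^{-1}$. We conclude by Lemma \ref{kappa} that $[L]_x\in\Q\kappa$.
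\end{proof}

\subsection{Proof of Theorem \ref{H2}}

Let $\theta\in H^2(\Gamma;\Q)$, and let $\tilde\Gamma$ be the corresponding central extension of $\Gamma$ by $\Q$. Fix $m\ge1$ such that $t_a=\tau_a^m\in\Gamma$ for all essential curves $a$. A {\it framing} is a choice of lifts $\tilde t_a\in\tilde\Gamma$ which is equivariant under conjugation.

\bigskip\noindent
{\bf Claim 1.} {\it A framing determines a class $\bar\theta\in H^2(\oM)$ which maps to $\theta$. If $\tilde\Gamma$ has a splitting over $\Gamma_{Y_0}$ whose image contains $\tilde t_a$ for all $a\subset Y_0$, then $\bar\theta$ vanishes on $\oM_{Y_0}$.}

\bigskip
For $x\in\oT$, the preimage $\tilde\Gamma_x$ of its stabilizer has, by (b), a unique retraction $\chi_x$ onto $\Q$ which kills $\tilde t_a$ for all the pinched curves $a$. Triangulate $\oM$ compatibly with its strata and with the image of $\oM_{Y_0}$, and lift the triangulation to $\oT$. Attach to the vertices $x$, in a $\tilde\Gamma$-equivariant way, $\Q$-torsors on which $\tilde\Gamma_x$ acts through $\chi_x$. The $\chi_x$'s of two adjacent vertices agree on the stabilizer of the edge, so we can choose equivariant isomorphisms of the torsors along the edges. Their holonomy around the triangles is an invariant $2$-cocycle. With the appropriate sign its class $\bar\theta$ maps to $\theta$, and it does not depend on the choices.

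A splitting as in the claim makes $\Gamma_{Y_0}$ act on the torsors over $\oT(Y_0)$, with stabilizers acting trivially. So, these torsors have an invariant section, and the cocycle is the coboundary of an invariant cochain on $\oT(Y_0)$.

\bigskip\noindent
{\bf Claim 2.} {\it Framings exist.}

\bigskip
We must show that the homomorphism $\gamma\mapsto[\tilde\gamma,\tilde t_a]\in\Q$ vanishes on the stabilizer of $a$ in $\Gamma$. One component $S_1$ of $\Sigma$ cut along $a$ has genus $\ge8$, thus $H_1(\Gamma_{S_1};\Q)=0$ by Proposition \ref{b1}. So, the homomorphism vanishes on $\Gamma_{S_1}$. If there is another component $S_2$, then the commutator pairing $\Gamma_{S_2}\times\Gamma_{S_1}\to\Q$ is bilinear, hence zero, and $t_a\in\Gamma_{S_1}$. The groups $\Gamma_{S_i}$ generate a finite index subgroup of the stabilizer, whence the claim.

\bigskip
By Claims 1 and 2 and Lemma \ref{reduced}, every class of $H^2(\Gamma)$ is reduced. We have $H^2(\MM;\Q)=\Q\lambda$ by \cite{Ha1}. So, by Lemma \ref{formal}, it remains to show that a class $\theta$ which vanishes on all the groups $\Gamma_{f(Y_0)}$ is zero.

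Call the subsurfaces $f(W)$ {\it blocks}. For each block $W'$, the extension splits over $\Gamma_{\Sigma\setminus W'}$, in a unique way by Proposition \ref{b1}. This gives a lift of $t_a$ for every curve $a$ disjoint from the interior of $W'$. Two disjoint blocks give the same lift, by Proposition \ref{b1} applied to the complement of their union.

Moreover, any two blocks in the complement of $a$ are joined by a chain of such blocks, consecutive ones being disjoint. It suffices to check this for blocks in $S_1$. The group $\MM(S_1)$ acts transitively on them. For a block $W'$ in standard position and each standard twist generator $f$ of $\MM(S_1)$, there is a block in $S_1$ disjoint from both $W'$ and $f^{\pm1}(W')$, since $S_1$ has genus $\ge8$. Induction on the word length gives the chains.

So, the lifts do not depend on the block, and they form a framing. By Claim 1, $\bar\theta$ vanishes on every $\oM_{f(Y_0)}$. By Lemma \ref{detect}, $\bar\theta=0$, thus $\theta=0$. \qed

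\section{Actions on the line and on the circle}

Let $\overline N$ be a smooth connected complex projective variety of dimension $\ge2$, let $E\subset\overline N$ be a non-empty simple normal crossing divisor, and let $N=\overline N\setminus E$. A {\it meridian} is an element of $\pi_1(N)$ represented by a small loop around a component of $E$.

\begin{proposition}\label{kahler}
Assume that, in every action of $G=\pi_1(N)$ on the line, every orbit of every meridian is bounded. If $G$ has a non-trivial action on the line, then some finite index subgroup of $G$ maps onto $\Z$.
\end{proposition}

The proof is analytic and independent of the rest of the paper, so we postpone it to Section 6. We first check the hypothesis.

\begin{lemma}\label{bounded}
Let $\rho\ge5$ and $n\le1$, and let a finite index subgroup $\Gamma$ of $\MM$ act on the line. Then every power $g\in\Gamma$ of a twist $\tau_a$ has bounded orbits.
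\end{lemma}

\begin{proof}
Otherwise, the complement of the fixed set of $g$ has an unbounded component $J$. The centralizer of $g$ preserves $J$ and acts on the circle $J/\langle g\rangle$. Let $S_1,S_2$ be subsurfaces with disjoint interiors which have $a$ as a common boundary component. By Lemma \ref{commute}, the translation number is a homomorphism on some $\Gamma_{S_i}$, and it is $\pm1$ on $g$.

If $a$ is non-separating, or if both its sides have genus $\ge2$, we can take $S_1$ and $S_2$ of genus $\ge2$. This contradicts Lemma \ref{transfer}. In the remaining case we take the two sides of $a$, of genus $1$ and $\rho-1$. By Lemma \ref{transfer}, some power of a non-separating twist has non-zero translation number on $J$. It has an unbounded orbit, which contradicts the first case.
\end{proof}

\begin{theorem}\label{line}
Let $\Sigma$ be closed of genus $\rho\ge5$, let $|\PP|\le1$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma,\PP)$. Then every action of $\Gamma$ on the line is trivial. In particular, $\Gamma$ is not left-orderable.
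\end{theorem}

\begin{proof}
As $\Homeo_+(\R)$ is torsion free, we may assume that $\Gamma$ is good. Then $N=M$ is smooth with fundamental group $\Gamma$. Let $\overline N\to\oM$ be a resolution, isomorphic over $M$, with simple normal crossing boundary. By (b), each meridian has a power which is a product of commuting powers of twists lying in $\Gamma$. By Lemma \ref{bounded}, its orbits are bounded in every action. We conclude by Propositions \ref{kahler} and \ref{b1}.
\end{proof}

\begin{theorem}\label{circle}
Let $\Sigma$ be closed of genus $\rho\ge15$, and let $\Gamma$ be a finite index subgroup of $\MM(\Sigma)$. Then every homomorphism $\Gamma\to\Homeo(\Ci)$ has finite image.
\end{theorem}

\begin{proof}
We may assume that the action preserves the orientation. By Theorem \ref{H2}, its rational Euler class is $r\lambda$ for some $r\in\Q$. Take two disjoint copies $W_1,W_2$ of $W$ in $\Sigma$. By Lemma \ref{commute}, this class vanishes on some $\Gamma_{W_i}$. But $\lambda$ does not vanish there, by (c) and (d) applied to $\MM(W_i)$. So, $r=0$.

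Hence the central extension of $\Gamma$ by $\Z$ formed by the lifts to $\R$ has a homomorphism to $\Q$ which is the identity on $\Z$. Its image is cyclic, so its kernel maps isomorphically onto a finite index subgroup of $\Gamma$. This kernel acts on the line, trivially by Theorem \ref{line}.
\end{proof}

\section{Proof of Proposition \ref{kahler}}

In this section $n=\dim_\C N$, $\tilde N$ is the universal cover, $p_0\in\tilde N$ is a base point, and $C$ denotes various constants.

Let $\omega_0$ be a K\"ahler form on $\overline N$. Let $\sigma_i$ be sections defining the components of $E$, with small Hermitian norms. Set
\[
V=\sum_i\log\log\|\sigma_i\|^{-2}\ge1,\qquad \omega=\omega_0-i\partial\db V .
\]
Then $\omega$ is a complete K\"ahler metric of Poincar\'e type on $N$, its lift to $\tilde N$ satisfies uniform local elliptic estimates (it has bounded geometry in quasi-coordinates \cite{Ko}), and all powers of $V$ are integrable. The norm $|dV|$ is bounded, and it is bounded away from $0$ near $E$.

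For small enough norms we have $\omega\ge(1-\frac1{4n})\omega_0$. The Laplacian $\Delta={\rm tr}_\omega\, i\partial\db$ satisfies $\Delta V={\rm tr}_\omega\omega_0-n$, and one eigenvalue of $\omega_0$ with respect to $\omega$ tends to $0$ near $E$. So, there is $R_0$ such that $\Delta V\le-\frac12$ and $|dV|\ge1/C$ where $V\ge R_0$. For $R\ge R_0$, the compact manifold $N_R=\{V\le R\}$ is a deformation retract of $N$.

By cutting off with functions of $V$, we see that $\int_Nd\alpha=0$ for every locally Lipschitz form $\alpha$ such that $|\alpha|+|d\alpha|$ is bounded by a constant times a power of $V$. We use this without further comment.

\subsection{A normalized action}

Fix a finite symmetric generating set of $G$. For an action without global fixed point, let $\mu(t)$ be the largest image of $t$ under a generator. Then $\mu$ is a homeomorphism, $\mu(t)>t$, and $\mu^{-1}(t)$ is the smallest image.

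\begin{lemma}\label{action}
There is an action of $G$ on the line such that $\mu(t)=t+1$, and $\sup_{k,t}|g^kt-t|<\infty$ for every meridian $g$.
\end{lemma}

\begin{proof}
Let $X$ be the compact space of non-trivial left-invariant total preorders on $G$. It is non-empty, and each of its points is induced by the orbit of a point $t$ in an action without global fixed point. Replacing $t$ by $\mu(t)$ defines a homeomorphism of $X$. Let $X_0$ be a minimal set of it.

Choose one meridian for each component of $E$. Let $F_r\subset X$ be the closed set where $\mu^{-r}(t)\le g^kt\le\mu^r(t)$ for all $k\in\Z$ and all the chosen meridians $g$. By hypothesis, the $F_r$'s cover $X$. By Baire's theorem, some $F_r\cap X_0$ has interior in $X_0$, thus every orbit in $X_0$ meets it with bounded gaps. Take an action which induces a point of $X_0$, and conjugate $\mu$ to the unit translation. The bound holds for the chosen meridians, by monotonicity. It passes to their conjugates, since each element of $G$ has bounded displacement.
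\end{proof}

We fix such an action. A function on $\tilde N\times\R$ is called {\it invariant} if it is so under the diagonal action of $G$.

\begin{lemma}\label{height}
Let $H:\R\to\R$ be non-decreasing with $H(t+1)-H(t)\le1$. There is an invariant function $k_H(p,t)$, smooth in $p$ and non-decreasing in $t$, such that $|d_pk_H|+|\Delta k_H|\le C$, and $|k_H(p,t)-H(t)|\le C_K$ for $p$ in any compact set $K$. The constants do not depend on $H$.
\end{lemma}

\begin{proof}
Cover $\overline N$ by finitely many polydisks $U_i$ adapted to $E$, with a smooth partition of unity $(\chi_i)$. Let $\tilde U_i$ be a component of the preimage of $U_i\setminus E$. Its stabilizer $A_i$ is abelian and generated by meridians, so its orbits have uniformly bounded diameter. Let $H_i(t)$ be the mean of $g\mapsto H(gt)$ for an invariant mean on $A_i$. Set
\[
k_H(p,t)=\sum_i\chi_i(p)\,H_i(\gamma_i^{-1}t),\qquad\text{where } p\in\gamma_i\tilde U_i .
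\]
Over the intersection of the supports of $\chi_i$ and $\chi_j$, only finitely many double cosets $A_i\gamma_i^{-1}\gamma_jA_j$ occur. So, the numbers $H_i(\gamma_i^{-1}t)$ in the sum differ by at most $C$. The estimates follow, because $\sum\chi_i=1$ and $\omega\ge\omega_0/2$.
\end{proof}

\subsection{Harmonic foliations}

A {\it harmonic foliation} over $N$ is a $G$-invariant set $\FF$ of harmonic functions on $\tilde N$, the {\it leaves}, not all constant, such that for each $(p,s)\in\tilde N\times\R$ exactly one leaf $u$ satisfies $u(p)=s$. We use the same definition over $N_R$, where harmonic functions are required to satisfy the Neumann condition.

The {\it slope} $\xi(p,s)=du(p)$ is a $1$-form on $N$ which depends on $s$. A prime denotes $\partial/\partial s$. The difference of two distinct leaves has constant sign, so, by Harnack's inequality, each of its derivatives is bounded by a constant times its absolute value. Hence $\xi$ and the higher derivatives of the leaves are locally Lipschitz in $(p,s)$, and their $s$-derivatives are bounded. Moreover, if $u_t$ is the leaf with $u_t(p_0)=t$, then $(p,t)\mapsto(p,u_t(p))$ is locally bi-Lipschitz. So, the chain rule holds almost everywhere, and the differential along the leaves is $d_\FF=d+\xi\wedge\partial/\partial s$.

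\begin{lemma}\label{compact}
Let $R\ge R_0$. There are a harmonic foliation $\FF_R$ over $N_R$ and an invariant function $h(p,t)$, non-decreasing in $t$, such that the leaves are the functions $h(\cdot,t)$, their monotone limits, and convex combinations which fill the gaps between these. On each compact set, the oscillations of the leaves are uniformly bounded.
\end{lemma}

\begin{proof}
Let $K\subset\tilde N_R$ be a compact connected set which contains $p_0$ and its images under the generators, and whose interior has translates covering $\tilde N_R$. Let $k=k_{\rm id}$. Let $h_L(p,t)$ be the probability that reflected Brownian motion from $p$ reaches $\{k(\cdot,t)\ge L\}$ before $\{k(\cdot,t)\le-L\}$. This function is invariant, non-decreasing in $t$, and harmonic where $|k|<L$.

There are $\gamma_j\in G$, $j\in\Z$, with $\gamma_0=1$ and $\gamma_j(0)=j$, such that $\gamma_{j+1}\gamma_j^{-1}$ is a generator. The sets $\gamma_j^{-1}K$ form a chain on which $k(\cdot,0)=j+O(1)$. So, for $L$ large, both exits have positive probability from $p_0$. Hence $h_L(\cdot,0)$ is not constant on the component of $\{|k(\cdot,0)|<L\}$ which contains $K$, nor on $K$, by unique continuation. So, the oscillation $m_L$ of $h_L$ on $K\times[-2,2]$ is positive.

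The translates of $(-2,2)$ cover $\R$. By invariance and Harnack's inequality, the increment of $h_L(p_0,\cdot)$ on $\gamma[-2,2]$ is at most $C_\gamma m_L$ for $L$ large. Using invariance and Harnack's inequality again, we see that $(h_L-h_L(p_0,0))/m_L$ is bounded on each compact subset of $\tilde N_R\times\R$ as $L\to\infty$. Let $h$ be its limit along an ultrafilter. It is invariant, harmonic in $p$, and has oscillation $1$ on $K\times[-2,2]$. Some $h(\cdot,t)$ is non-constant, because a monotone invariant function of $t$ alone is constant.

Add the monotone limits and fill the gaps by segments. Each of $\inf_th$ and $\sup_th$ is either infinite or an invariant harmonic function, that is, a constant. So, we get a foliation of $\tilde N_R\times J$ for some open interval $J$. The leaves are harmonic, thus ${\rm div}\,\xi+\langle\xi,\xi'\rangle=0$. Integrating over $N_R$, we find that
\begin{equation}\label{flux}
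\int_{N_R}|\xi(\cdot,s)|^2\quad\text{is a positive constant.}
\end{equation}
At a finite end of $J$, $\xi$ would tend to $0$ by Harnack's inequality. So, $J=\R$.

Finally, let $K'$ be a large compact connected domain with Lipschitz boundary. Define $t_s(p)$ by $u_{t_s(p)}(p)=s$, and let $t(s)$ be its mean over $K'$. On $K'$, Harnack's inequality gives $|dt_s|\le C|\xi(\cdot,s)|$ and $|u_{t(s)}-s|\le C|t(s)-t_s|$. By (\ref{flux}) and Poincar\'e's inequality, $u_{t(s)}-s$ is bounded in $L^2(K')$ independently of $s$. Being harmonic, it is uniformly bounded on any smaller compact set. Since $s\mapsto t(s)$ is onto, this applies to all the leaves.
\end{proof}

\begin{lemma}\label{exist}
There is a harmonic foliation $\FF$ over $N$ such that the derivatives of order $1$, $2$ and $3$ of all its leaves are bounded by $CV$.
\end{lemma}

\begin{proof}
Fix a compact set $K$ which contains $p_0$ and its images under the generators, and whose translates cover $\tilde N_{R_0}$. For $R$ large, scale $\FF_R$ and $h$ so that the supremum of the oscillations of the leaves on $K$ is $1$. By invariance, $H=h(p_0,\cdot)$ satisfies $H(t+1)-H(t)\le1$.

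The invariant function $w=h-k_H$ is bounded, by Lemma \ref{compact}. With constants independent of $R$, we have $|w|\le C$ over $N_{R_0}$, $|\Delta w|\le C$, and the normal derivative of $w$ along $\partial N_R$ is bounded by $C$. So, for some $C_1$ independent of $R$, the bounded functions $\pm w-C_1V$ are subharmonic where $V\ge R_0$, with non-positive outward derivative where $V=R$. Reflected Brownian motion reaches $\tilde N_{R_0}$ almost surely, hence $|w|\le C+C_1V$.

It follows that the oscillation of any leaf on a unit ball is at most $CV$. The elliptic estimates give the bounds on the derivatives at distance $\ge1$ from $\partial N_R$. Adding a constant to all the leaves, we may assume that the leaf through $(p_0,0)$ has oscillation $\ge\frac12$ on $K$. By Harnack's inequality and Ascoli's theorem, a subsequence of the foliations converges, as $R\to\infty$, to the required $\FF$.
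\end{proof}

\subsection{Two integrations by parts}

Let $a$ be the $(1,0)$-part of the slope of $\FF$, and let $b=a'$. For a $4$-form $\alpha$ on $N$, write $\langle\alpha\rangle=\int_N\alpha\wedge\omega^{n-2}$. We omit the wedge signs. We use twice the following remark: a locally Lipschitz function $y:\R\to\R$ such that $y'\ge y^2/C$ almost everywhere, or $y'\le-y^2/C$ almost everywhere, is zero. Otherwise it would blow up in finite time.

\begin{lemma}\label{pluri}
The leaves of $\FF$ are pluriharmonic.
\end{lemma}

\begin{proof}
Let $\Theta(p,s)=\db\partial u(p)$, where $u$ is the leaf through $(p,s)$. This form is imaginary and primitive, thus $\langle\Theta^2\rangle$ is a positive multiple of $\|\Theta(\cdot,s)\|_{L^2}^2$. Differentiating at fixed $s$, we have
\[
\db a=\Theta-\bar a\,b,\qquad \db\Theta=-\bar a\,\Theta' .
\]
By Stokes' formula, $0=\langle(da)^2\rangle=\langle(\db a)^2\rangle=\langle\Theta^2\rangle+2\langle\Theta\,b\,\bar a\rangle$. Taking conjugates as well, we get
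\[
\langle\Theta\,b\,\bar a\rangle=\langle\Theta\,a\,\bar b\rangle=-\tfrac12\langle\Theta^2\rangle .
\]
Similarly, $0=\langle\db(\Theta a)\rangle=\langle\Theta'a\,\bar a\rangle+\langle\Theta^2\rangle+\langle\Theta\,b\,\bar a\rangle$, thus $\langle\Theta'a\,\bar a\rangle=-\frac12\langle\Theta^2\rangle$. So, the real function $y(s)=\langle\Theta\,a\,\bar a\rangle$ satisfies $y'=-\frac32\langle\Theta^2\rangle$ almost everywhere. Since $|a|\le CV$, we have $y^2\le C\langle\Theta^2\rangle$. Hence $y=0$, and $\Theta=0$.
\end{proof}

\begin{lemma}\label{rank}
If $v_1$ and $v_2$ are differences of leaves, then $\partial v_1\wedge\partial v_2=0$.
\end{lemma}

\begin{proof}
For almost every $t$, the function $f=\partial u_t/\partial t$ is positive and pluriharmonic, and $b=\partial f/f$ along $u_t$. Set $T=i\,b\,\bar b$. The form $fT=i\,\partial f\,\db f/f$ is closed on the leaf, and $ds=f\,dt$. Hence
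\begin{equation}\label{closed}
\int_\R\langle T\,d_\FF\alpha\rangle\,ds=0
\end{equation}
for every Lipschitz $1$-form $\alpha(p,s)$ with compact support in $N\times\R$. By cutting off, this remains true if $\alpha$ has compact support in $s$ only and $|\alpha|+|d_\FF\alpha|\le CV$.

For $r>0$, set $c_r(p,s)=a(p,s+r)-a(p,s)$. As $\db a=-\bar a\,b$, the $(1,1)$-part of $d_\FF c_r$ is $(\partial c_r/\partial r)\,\bar c_r$. So, if
\[
\alpha_r=i\int_0^r(c_x-\bar c_x)\,dx ,
\]
then the $(1,1)$-part of $d_\FF\alpha_r$ is $i\,c_r\bar c_r$. Set $m(s,r)=\langle T\,i\,c_r\bar c_r\rangle\ge0$. Applying (\ref{closed}) to $\chi(s)\alpha_r$ for all test functions $\chi$, we get $m(s,r)=\frac{\partial}{\partial s}\langle T\,\xi\,\alpha_r\rangle$ as distributions.

Fix $r_0>0$ and set $y(s)=\int_0^{r_0}\langle T\,\xi\,\alpha_r\rangle\,dr$. Then $y'=\int_0^{r_0}m(s,r)\,dr$, which is bounded. The Cauchy--Schwarz inequality for the non-negative form $T\omega^{n-2}$ gives $y^2\le Cy'$. Hence $y=0$ and $m=0$. So, $b\wedge c_r=0$ almost everywhere. Differentiating in $r$, we get $b(p,s_1)\wedge b(p,s_2)=0$ for almost all $(p,s_1,s_2)$. We conclude by integrating in $s_1$ and $s_2$.
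\end{proof}

\subsection{End of the proof}

We assume that no finite index subgroup of $G$ maps onto $\Z$, and we look for a contradiction.

Suppose that all differences of leaves are constant. Then $\xi$ is a closed form on $N$, hence it is exact, and the leaves descend to $N$. For a leaf $u$, the integral of ${\rm div}(\arctan(u)\nabla u)$ vanishes, thus $u$ is constant. This is excluded by the definition of $\FF$. So, some difference is non-constant.

\bigskip\noindent
{\bf Claim.} {\it There are a homomorphism $\varrho:G\to\PSL$ and a non-constant equivariant holomorphic map $\phi$ from $\tilde N$ to the disk $\D$, such that every difference of leaves is the pull-back of a harmonic function on $\D$.}

\bigskip
Let $\mathcal A$ be the set of holomorphic functions on $\tilde N$ whose real part is a difference of leaves. Call {\it branch} the germ at $0$ of a family $(g_F)_{F\in\mathcal A}$ of holomorphic functions on a common disk, not all constant, which does not factor through a map ramified at $0$. Branches which differ by a change of variable are identified. As in Weierstrass' construction of an analytic configuration, moving the center makes the set of branches a (disconnected) Riemann surface. Each $F\in\mathcal A$ defines a holomorphic function on it, and $G$ acts on it.

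We use the factorization theorem of Mattei and Moussu \cite{MMo}: if a holomorphic germ $w$ vanishes at the origin and is not a proper power, then every germ $F$ with $dF\wedge dw=0$ is a holomorphic function of $w$. By Lemma \ref{rank}, near any point of $\tilde N$, all the elements of $\mathcal A$ are functions of one such $w$. Restricting to a disk on which $w$ is non-constant, we see that these functions have a common radius of convergence. So, the family $\mathcal A$ factors locally through a unique branch. This defines an equivariant holomorphic map from $\tilde N$ to the surface of branches. Its image is open and connected, and it carries a non-constant positive harmonic function, so it is hyperbolic. Lifting to its universal cover proves the claim.

\bigskip
The group $\varrho(G)$ is infinite, because a finite cover of $N$ has no non-constant bounded holomorphic function. If it is not dense in $\PSL$, then it is discrete or solvable. Being finitely generated, linear and infinite, it then has a finite index subgroup which maps onto $\Z$. So, $\varrho(G)$ is dense. In particular, the open invariant set $\phi(\tilde N)$ is $\D$.

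Write $u_t=u_0+\hat u_t\circ\phi$. The graphs of the harmonic functions $\hat u_t$ foliate $\D\times\R$, with slope $\hat\xi$, say. Since $\phi$ is open and onto, Lemma \ref{exist} shows that their oscillations are locally bounded, uniformly in $t$. So, $\hat\xi(\cdot,s)$ is locally bounded and locally Lipschitz, uniformly in $s$. Moreover,
\[
\xi(p,s)=du_0(p)+\phi^*\hat\xi\big(\phi(p),s-u_0(p)\big).
\]
Let $A$ and $\hat A$ be the limits, along one ultrafilter, of the means of $\xi$ and $\hat\xi$ over $s\in[-L,L]$, as $L\to\infty$. They are locally Lipschitz $1$-forms on $N$ and on $\D$, with $|A|+|dA|\le CV$ and $A=du_0+\phi^*\hat A$.

Since $dA=\phi^*d\hat A$, the form $d\hat A$ is invariant under $\varrho(G)$, hence under $\PSL$. So, it is a constant multiple of the area form. The constant is zero, because $\int_NdA\wedge\omega^{n-1}=0$ and $\phi$ is holomorphic and non-constant. Hence $\hat A=d\hat F$ for some function $\hat F$, and the closed form $A$ is exact on $N$. So, $F=u_0+\hat F\circ\phi$ is $G$-invariant.

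We have $u_t-F=(\hat u_t-\hat F)\circ\phi$, thus the set of functions $\hat u_t-\hat F$ is invariant under $\varrho(G)$. It is closed under locally uniform limits, so it is invariant under $\PSL$. Each of these functions is determined by its value at any one point, so it is fixed by every rotation, and it is therefore constant. It follows that all differences of leaves are constant: a contradiction. \qed

\end{document}
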